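\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{claim}[equation]{Claim}
\newtheorem{corl}[equation]{Corollary}
\newtheorem{conj}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\dchi}{\vec{\chi}}
\newcommand{\dalpha}{\vec{\alpha}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Coloring digraphs with forbidden subdigraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Erd\H{o}s and Neumann-Lara conjectured that every oriented graph of maximum degree $\Delta$ can be partitioned into $O(\Delta/\log\Delta)$ acyclic sets. The known upper bounds are linear in $\Delta$. We prove that $O(\Delta/\sqrt{\log\Delta})$ acyclic sets suffice. We also prove that every $n$-vertex oriented graph of average degree $d$ has an acyclic set of size $\Omega(n\log d/(d\log\log d))$, which is optimal up to the factor $\log\log d$. Both results hold, more generally, for digraphs that exclude an arbitrary fixed subdigraph.
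\end{abstract}

\maketitle

\section{Introduction}

Our digraphs are finite and have no loops or parallel arcs. Two opposite arcs form a \emph{digon}, and a digraph without digons is an \emph{oriented graph}. Adjacency, degrees and distances refer to the underlying simple graph, and logarithms are natural. A vertex set is \emph{acyclic} if it contains no directed cycle. We write $\dalpha(D)$ for the largest size of an acyclic set in $D$, and $\dchi(D)$ for the \emph{dichromatic number} \cite{NL}, the least number of acyclic sets that cover $D$. This paper is about the following conjecture, which was also posed by McDiarmid and Mohar (see \cite{HM}).

\begin{conj}[Erd\H{o}s--Neumann-Lara \cite{Erd}]\label{conj:ENL}
Every oriented graph $D$ of maximum degree $\Delta\geq 2$ satisfies $\dchi(D)=O(\Delta/\log\Delta)$.
\end{conj}

The order of magnitude would be best possible, because the largest acyclic set in a random tournament has logarithmic size \cite{EM}.

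Call $D$ \emph{$F$-free} if it has no subdigraph isomorphic to $F$. Conjecture~\ref{conj:ENL} says that forbidding a digon saves a logarithmic factor over the greedy bound $\Delta+1$. For undirected graphs, Alon, Krivelevich, and Sudakov \cite{AKS} conjectured that forbidding any fixed subgraph has this effect. Johansson proved it for triangles \cite{Joh1}, and up to a factor $\log\log\Delta$ in general \cite{Joh2}; see also \cite{Mol}. For bipartite $F$, Anderson, Bernshteyn, and Dhawan \cite{ABD} obtained the bound $(1+o(1))\Delta/\log\Delta$. Dhawan, Janzer, and Methuku \cite{DJM} proved the conjecture for $3$-colorable $F$, and the leading constant $1$ has since been reached for these graphs too \cite{Three}. Recent preprints of OpenAI \cite{OAI1,OAI2} settle the undirected conjecture and its counterpart for independent sets.

None of this applies to oriented graphs, whose underlying graphs may contain cliques on $\Delta+1$ vertices, and much less is known about them. Harutyunyan and Mohar \cite{HM} improved the greedy bound by a constant factor. They conjectured that $\lceil k/2\rceil+1$ colors suffice when all in- and out-degrees equal $k$. Better constants were found by Golowich \cite{Gol} and by Kawarabayashi and Picasarri-Arrieta \cite{KP}. To the best of our knowledge, no bound of the form $o(\Delta)$ has been proved. The same goes for a single acyclic set. Aharoni, Berger, and Kfir \cite{ABK} conjectured a precise form of the bound $\dalpha(D)=\Omega(n\log d/d)$ for oriented graphs with $n$ vertices and average degree $d$, but we know of no earlier general bound that exceeds $n/d$ by more than a constant factor.

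\begin{theo}\label{theo:oriented}
Every oriented graph $D$ with $n$ vertices, average degree at most $d$, and maximum degree at most $\Delta$, where $d,\Delta\geq 3$, satisfies
\[
 \dalpha(D)=\Omega\left(\frac{n\log d}{d\log\log d}\right)
 \qquad\text{and}\qquad
 \dchi(D)=O\left(\frac{\Delta}{\sqrt{\log\Delta}}\right).
\]
\end{theo}

We do not prove Conjecture~\ref{conj:ENL} in full. Disjoint unions of random tournaments show that the first bound is within a factor $O(\log\log d)$ of the truth, and that the second is within a factor $O(\sqrt{\log\Delta})$.

The digon can be replaced by any forbidden subdigraph. A \emph{biclique} of order $r$ is a set of $r$ vertices that are pairwise joined by digons. If $F$ has $r$ vertices, then an $F$-free digraph has no biclique of order $r$. Our main results are the next two theorems, and Theorem~\ref{theo:oriented} is their case $r=2$.

\begin{theo}\label{theo:acyclic}
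There is a constant $c>0$ such that the following holds for all $r\geq 2$ and $d\geq 3$. If $D$ is an $n$-vertex digraph of average degree at most $d$ with no biclique of order $r$, then
\[
 \dalpha(D)\geq \frac{c\,n\log d}{r\,d\log\log d}.
\]
\end{theo}

\begin{theo}\label{theo:color}
There is a constant $C$ such that the following holds for all $r\geq 2$ and $\Delta\geq 3$. If $D$ is a digraph of maximum degree at most $\Delta$ with no biclique of order $r$, then
\[
 \dchi(D)\leq C\Delta\left(\frac{1}{\sqrt{\log\Delta}}+\frac{r\log\log\Delta}{\log\Delta}\right).
\]
\end{theo}

When every arc lies in a digon, acyclic sets are independent sets, and Theorem~\ref{theo:acyclic} becomes Shearer's bound \cite{She} for $K_r$-free graphs. In that special case, \cite{OAI1,OAI2} give stronger results.

We record three consequences. Let $\dchi_f(D)$ be the fractional dichromatic number, the least total weight of a fractional cover of $D$ by acyclic sets.

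\begin{corl}\label{corl}
Let $D$ be an oriented graph, and let $\Delta,m,k\geq 3$.
\begin{enumerate}
 \item[(i)] If $D$ has maximum degree at most $\Delta$, then $\dchi_f(D)=O(\Delta(\log\log\Delta)^2/\log\Delta)$.
 \item[(ii)] If $D$ has at most $m$ arcs, then $\dchi(D)=O(\sqrt{m\log\log m}/\log m)$.
 \item[(iii)] If $d^+(v)d^-(v)\leq k^2$ for all $v$, then $\dchi(D)=O(k/(\log k)^{1/4})$.
\end{enumerate}
\end{corl}

Random tournaments show that (i) and (ii) are tight up to the powers of $\log\log$. Part (iii) proves the Harutyunyan--Mohar conjecture for all large $k$.

Here is the idea of the proofs. A set is acyclic exactly when its vertices can be labeled so that the labels increase along every arc. We study random partial labelings in which arcs that fail to increase are penalized but not forbidden. Call an arc \emph{tied} if its ends have the same label. Our key estimate, Lemma~\ref{lemma:key}, is stated in \S\ref{sec:labeling} and proved in \S\ref{sec:key}. It implies that any kind of arc whose penalty exceeds that of a tied arc by a large multiple of $\log\log\Delta$ is rare, and can be forbidden almost for free. Now split each label into two at random. A quarter of the tied arcs become increasing, so the penalty on the others can be multiplied by $4/3$ without decreasing the partition function. We then forbid the arcs that became decreasing, and repeat. After $O(\log\log\Delta)$ rounds the penalty is so high that ties disappear. This proves Theorem~\ref{theo:acyclic} in \S\ref{sec:acyclic}. That argument controls only an average over the vertices. For coloring we need an estimate at every vertex, which we obtain from a different system of labels in \S\ref{sec:color}. Corollary~\ref{corl} is derived in \S\ref{sec:corl}.

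Several ingredients come from earlier work. Resampling a neighborhood of a random independent set goes back to Shearer \cite{She} and was developed in \cite{DJPR,DKPS}. Its use for coloring is due to Molloy \cite{Mol}, and we combine it with the lopsided Local Lemma as Bernshteyn did in \cite{Ber}. Passing repeatedly to neighborhoods in order to find a sparse part of a $K_r$-free graph is an idea from \cite{AEKS}.

\section{Preliminaries}

We write $N(v)$ for the set of neighbors of $v$, and $N[v]=N(v)\cup\{v\}$. Two adjacent vertices form a \emph{simple pair} if exactly one arc joins them. Let $N_1(v)$ be the set of vertices that form a simple pair with $v$.

Jensen's inequality will be used in the following form. If $W$ is a positive function on a finite set and $\pi$ is a probability distribution on that set, then
\begin{equation}\label{eq:jensen}
 \log\sum_\sigma W(\sigma)\geq \E_{\sigma\sim\pi}\log\frac{W(\sigma)}{\pi(\sigma)}.
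\end{equation}
The proof of Theorem~\ref{theo:color} needs two more standard tools.

\begin{theo}[Lopsided Local Lemma \cite{ES}]\label{theo:LLL}
Let $(A_z)_{z\in V}$ be finitely many events. For each $z$, let $\Gamma(z)\subseteq V$ be a set of size at most $k$ that contains $z$. Suppose that
\[
 \P[A_z\mid \text{no $A_{z'}$ with $z'\in U$ occurs}]\leq p
\]
whenever $U\cap\Gamma(z)=\emptyset$ and the condition has positive probability. If $4pk\leq 1$, then with positive probability no $A_z$ occurs.
\end{theo}

\begin{theo}[Hoeffding \cite{Hoe}]\label{theo:hoeffding}
If $X$ is a sum of $b$ independent random variables with values in $[-R,R]$, then $\P[X\geq\E X+\xi]\leq\exp(-\xi^2/(2bR^2))$ for all $\xi\geq0$.
\end{theo}

\section{The Random Labeling Procedure}\label{sec:labeling}

Until the end of \S\ref{sec:color}, $D$ is a digraph with $n$ vertices, maximum degree at most $\Delta$, and no biclique of order $r\geq2$. We assume that $\Delta$ exceeds a sufficiently large absolute constant, and we set
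\[
 t=\lceil 20\log\Delta\rceil,\qquad K=(24t)^{r-1}.
\]

\begin{defn}
A \emph{labeling system} on $D$ consists of:
\begin{itemize}
 \item a set $\Sigma$ of at most $\Delta$ \emph{labels};
 \item an \emph{activity} $\lambda(a)\in(0,1]$ for each $a\in\Sigma$;
 \item a \emph{factor} $\kappa(u,a;v,b)=\kappa(v,b;u,a)\in[0,1/e]$ for all adjacent $u,v$ and all $a,b\in\Sigma$.
\end{itemize}
A \emph{labeling} is a map $\sigma\colon S\to\Sigma$ defined on a set $S=S(\sigma)\subseteq V(D)$. Its \emph{weight} is
\[
 W(\sigma)=\prod_{v\in S}\lambda(\sigma(v))\prod_{\{u,v\}\subseteq S\text{ adjacent}}\kappa(u,\sigma(u);v,\sigma(v)).
\]
The \emph{partition function} is $Z=\sum_\sigma W(\sigma)$. The \emph{Random Labeling Procedure} outputs $\sigma$ with probability $W(\sigma)/Z$.
\end{defn}

For $v\notin S$, giving $v$ the label $a$ multiplies the weight of $\sigma$ by
\[
 y_\sigma(v,a)=\lambda(a)\prod_{u\in N(v)\cap S}\kappa(v,a;u,\sigma(u)).
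\]
For $v\in S$, put $y_\sigma(v,a)=0$. In both cases,
\begin{equation}\label{eq:ybound}
 y_\sigma(v,a)\leq \lambda(a)\,e^{-|N(v)\cap S|}\leq 1.
\end{equation}
Write $\sigma-x$ for $\sigma$ with the label of $x$ erased. Erasing labels gives the following identities, for any function $f$ on labelings and any $u\in N(x)$:
\begin{align}
 \E\big[\ind[\sigma(x)=a]\,f(\sigma-x)\big]&=\E\big[y_\sigma(x,a)f(\sigma)\big],\label{eq:one}\\
 \E\big[\ind[\sigma(x)=a,\ \sigma(u)=b]\,f(\sigma-x-u)\big]&=\kappa(x,a;u,b)\,\E\big[y_\sigma(x,a)y_\sigma(u,b)f(\sigma)\big].\label{eq:two}
\end{align}
We drop the subscript $\sigma$ when it is clear. Define
\[
 c_\sigma(v,a)=\sum_{u\in N_1(v)}y_\sigma(u,a),
\]
and, for each vertex $x$,
\begin{align*}
 p(x)&=\P[x\in S]=\E\sum_{a}y(x,a),\\
 T(x)&=\E\sum_{a}y(x,a)\,c(x,a)=\E\sum_a\sum_{u\in N_1(x)}y(x,a)\,y(u,a),\\
 M(x)&=\E\sum_{a,b}\sum_{u\in N(x)}y(x,a)\,y(u,b)\,\ind[c(u,b)\leq c(x,a)].
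\end{align*}
Thus $T(x)$ measures how readily $x$ and a neighbor in $N_1(x)$ could be added with the \emph{same} label. The quantity $M(x)$ does this for all neighbors and \emph{arbitrary} labels, with each pair charged to an end at which $c$ is largest. The next lemma bounds $M(x)$ in terms of $T(x)$.

\begin{lemma}\label{lemma:key}
In every labeling system, every vertex $x$ satisfies
\begin{gather}
 \E\big[|N(x)\cap S|\,\ind[x\in S]\big]\leq t\,p(x)+\Delta^{-18},\label{eq:degree}\\
 M(x)\leq K|\Sigma|\big(p(x)+T(x)\big)+\Delta^{-16}.\label{eq:key}
\end{gather}
This remains true if all probabilities and expectations are conditioned on the restriction of $\sigma$ to a set disjoint from $N[x]$.
\end{lemma}

\section{Proof of Lemma \ref{lemma:key}}\label{sec:key}

The identities \eqref{eq:one} and \eqref{eq:two}, and the counting argument below, only compare labelings that agree outside $N[x]$. So the conditional statement has the same proof, and we omit the conditioning from the notation.

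By \eqref{eq:one}, the left side of \eqref{eq:degree} equals $\E\sum_a y(x,a)|N(x)\cap S|$. Labelings with $|N(x)\cap S|\leq t$ contribute at most $t\,p(x)$. By \eqref{eq:ybound}, the others contribute at most $|\Sigma|\Delta e^{-t}\leq\Delta^{-18}$. This proves \eqref{eq:degree}.

Call $\sigma$ \emph{crowded} if there are a label $b$ and a number $\theta\geq0$ such that
\[
 \sum_{u\in N(x):\ c(u,b)\leq\theta}y(u,b)>K(1+\theta).
\]
We show that a crowded labeling has extensions of large total weight, and hence is unlikely.

\begin{claim}\label{claim:crowded}
$\P\big[\sigma\text{ is crowded and }|N(x)\cap S|\leq t\big]\leq e^{-t}$.
\end{claim}

\begin{proof}
Fix such a labeling $\sigma$, together with $b$ and $\theta$ as in the definition. The \emph{mass} of a vertex set $Y$ is $y(Y)=\sum_{u\in Y}y(u,b)$. Let $Y_0$ be the set of all $u\in N(x)$ with $y(u,b)>0$ and $c(u,b)\leq\theta$. Then $Y_0\cap S=\emptyset$ and $y(Y_0)>K(1+\theta)$.

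If some $u\in Y_j$ is joined by digons to a subset of $Y_j$ of mass greater than $y(Y_j)/(4t)$, let $Y_{j+1}$ be that subset. Each $Y_j$ is nonempty and has no biclique of order $r-j$, so the process stops at a set $Y=Y_j$ with $j\leq r-2$. Therefore
\[
 y(Y)\geq \frac{K(1+\theta)}{(4t)^{r-2}}\geq 24t(1+\theta).
\]
For $u\in Y$, the set $N[u]\cap Y$ consists of $u$, some vertices of $N_1(u)$, and some vertices joined to $u$ by digons. Hence
\[
 y(N[u]\cap Y)\leq 1+\theta+\frac{y(Y)}{4t}\leq\frac{y(Y)}{2t}.
\]
Choose distinct, pairwise nonadjacent vertices $u_1,\ldots,u_t\in Y$ one at a time. At every step the admissible vertices have mass at least $y(Y)/2$. Summing over all sets of $t$ pairwise nonadjacent vertices of $Y$, we get
\[
 \sum_{\{u_1,\ldots,u_t\}}\ \prod_{i=1}^t y(u_i,b)\geq\frac{(y(Y)/2)^t}{t!}\geq 12^t.
\]
Giving the label $b$ to $u_1,\ldots,u_t$ multiplies the weight of $\sigma$ by $\prod_i y(u_i,b)$. So the labelings $\sigma'$ obtained in this way have total weight at least $12^tW(\sigma)$.

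Each $\sigma'$ labels at most $2t$ vertices of $N(x)$, and $\sigma$ is recovered by erasing some of these labels. Hence $\sigma'$ arises from at most $4^t$ labelings $\sigma$. Summing over $\sigma$ shows that the probability in the claim is at most $(4/12)^t\leq e^{-t}$.
\end{proof}

Claim~\ref{claim:crowded} and \eqref{eq:ybound} give $\E\big[y(x,a)\,\ind[\sigma\text{ is crowded}]\big]\leq 2e^{-t}$ for every $a$. So crowded labelings contribute at most $2|\Sigma|^2\Delta e^{-t}\leq\Delta^{-16}$ to $M(x)$. If $\sigma$ is not crowded, take $\theta=c(x,a)$ to see that
\[
 \sum_{b}\sum_{u\in N(x)}y(u,b)\,\ind[c(u,b)\leq c(x,a)]\leq K|\Sigma|\,(1+c(x,a)).
\]
Multiplying by $y(x,a)$, summing over $a$, and taking expectations yields \eqref{eq:key}. \qed

\section{Proof of Theorem \ref{theo:acyclic}}\label{sec:acyclic}

Set $B=\log(2Kt^5)$, so that $B=O(r\log\log\Delta)$. We first show that factors much smaller than the factor of a tie can be replaced by zero.

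\begin{lemma}\label{lemma:forbid}
Consider a labeling system with $|\Sigma|\leq t^3$ in which every activity equals $\lambda\leq e^{-1/t}$. Suppose that, for some $\gamma\geq0$, we have $\kappa(u,a;v,a)=e^{-1-\gamma}$ for all simple pairs $\{u,v\}$ and all labels $a$. Mark any collection of factors, each of which is at most $e^{-1-\gamma-B}$. Replace the marked factors by $0$ and multiply the activities by $e^{1/t}$. Then $\log Z$ decreases by at most $n\Delta^{-16}$.
\end{lemma}

\begin{proof}
For $s\geq0$, let $Z(s)$ be the partition function obtained by multiplying the marked factors by $e^{-s}$ and the activities by $\exp((1-e^{-s})/t)$. We must compare $Z(0)$ with $\lim_{s\to\infty}Z(s)$. Let $Q(\sigma)$ be the number of marked factors in the product that defines $W(\sigma)$. Taking expectations in the system with parameter $s$, we have
\begin{equation}\label{eq:derivative}
 \frac{d}{ds}\log Z(s)=\frac{e^{-s}}{t}\,\E|S|-\E Q.
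\end{equation}
For any $\sigma$, any adjacent $x,u$, and any labels $a,b$, at least one of $c(u,b)\leq c(x,a)$ and $c(x,a)\leq c(u,b)$ holds. So \eqref{eq:two} gives
\[
 \E Q\leq e^{-1-\gamma-B-s}\sum_x M(x).
\]
The factors of simple pairs with equal labels are not marked, since $B>0$. By \eqref{eq:two} and \eqref{eq:degree},
\[
 e^{-1-\gamma}\,T(x)=\sum_a\sum_{u\in N_1(x)}\P[\sigma(x)=\sigma(u)=a]\leq t\,p(x)+\Delta^{-18}.
\]
Now \eqref{eq:key} and the choice of $B$ imply
\[
 e^{-1-\gamma-B}M(x)\leq\frac{Kt^3\big((1+t)p(x)+\Delta^{-18}\big)+\Delta^{-16}}{2Kt^5}\leq\frac{p(x)}{t}+\Delta^{-16}.
\]
Hence $\E Q\leq e^{-s}(\E|S|/t+n\Delta^{-16})$, and the derivative in \eqref{eq:derivative} is at least $-e^{-s}n\Delta^{-16}$. Integrating over $s\geq0$ completes the proof.
\end{proof}

In the rest of this section, labels are integers. A simple pair of labeled vertices, with arc $u\to v$, is \emph{forward} if $\sigma(u)<\sigma(v)$ and \emph{tied} if $\sigma(u)=\sigma(v)$. Let $J$ be the least integer with $(4/3)^J\geq t$. Since $t$ is large, $2^J\leq t^3$ and $J+1\leq t$. For $0\leq j\leq J$, put
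\[
 \gamma_j=\big(3+(4/3)^j\big)B,\qquad \mu_j=e^{-1+(j+1)/t}\leq1.
\]
Note that $\gamma_0=4B$ and $\gamma_{j+1}+B=\frac43\gamma_j$. \emph{System $j$} has the labels $0,\ldots,2^j-1$, each with activity $2^{-j}\mu_j$. Its factors are $e^{-1}$ for forward pairs, $e^{-1-\gamma_j}$ for tied pairs, and $0$ for all other adjacent pairs. Let $Z_j$ be its partition function.

\begin{lemma}\label{lemma:split}
For $0\leq j<J$, we have $\log Z_{j+1}\geq\log Z_j-n\Delta^{-16}$.
\end{lemma}

\begin{proof}
We pass through an intermediate system with the labels $0,\ldots,2^{j+1}-1$, each with activity $2^{-j-1}\mu_j$. Call a simple pair \emph{inverted} if its arc goes from a label $2a+1$ to the label $2a$. The factors of the intermediate system are
\[
 e^{-1}\ \text{for forward pairs},\qquad e^{-1-\gamma_{j+1}}\ \text{for tied pairs},\qquad e^{-1-\gamma_{j+1}-B}\ \text{for inverted pairs},
\]
and $0$ otherwise. Mark the factors of inverted pairs. The operation in Lemma~\ref{lemma:forbid} then produces system $j+1$. So it suffices to show that the intermediate partition function is at least $Z_j$.

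Let $\sigma$ have positive weight $W(\sigma)$ in system $j$, and let $\tau$ be its number of tied pairs. Independently at each labeled vertex, replace the label $a$ by $2a$ or $2a+1$, each with probability $1/2$. Forward pairs stay forward. A tied pair becomes forward with probability $1/4$. Otherwise it is tied or inverted, and its factor is at least $e^{-1-4\gamma_j/3}$. Let $\tau'$ be the number of pairs that are now tied or inverted, so $\E\tau'=3\tau/4$. By convexity, the $2^{|S|}$ possible outcomes have total weight at least
\[
 W(\sigma)\,e^{\gamma_j\tau}\,\E\,e^{-4\gamma_j\tau'/3}\geq W(\sigma).
\]
Different labelings $\sigma$ have disjoint sets of outcomes, so summing over $\sigma$ finishes the proof.
\end{proof}

Let $g=1+5B$, let $m(S)$ be the number of adjacent pairs in $S$, and put
\[
 Z_*=\sum_{S\subseteq V(D)}e^{-|S|-g\,m(S)}.
\]

\begin{lemma}\label{lemma:count}
The number $\mathcal N$ of acyclic sets in $D$ satisfies $\log\mathcal N\geq\log Z_*-n\Delta^{-15}$.
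\end{lemma}

\begin{proof}
Consider the system with one label of activity $e^{-1}$, the factor $e^{-1-4B}$ for simple pairs, and the factor $e^{-1-5B}$ for digons. Its partition function is at least $Z_*$. Marking the digons and applying Lemma~\ref{lemma:forbid} gives $\log Z_0\geq\log Z_*-n\Delta^{-16}$. By Lemma~\ref{lemma:split},
\[
 \log Z_J\geq\log Z_*-(J+1)n\Delta^{-16}.
\]
Next, let $Z_J(\gamma)$ be the partition function of system $J$ with $\gamma$ in place of $\gamma_J$. The activities sum to at most $1$. So by \eqref{eq:ybound} and \eqref{eq:two}, each simple pair is tied with probability at most $e^{-\gamma}$, and therefore $\frac{d}{d\gamma}\log Z_J(\gamma)\geq-n\Delta e^{-\gamma}$. Since $\gamma_J\geq t$, letting $\gamma\to\infty$ decreases $\log Z_J$ by at most $n\Delta^{-19}$.

In the limit, a labeling has positive weight only if all its adjacent pairs are forward, and then its domain is acyclic. The labelings with a given domain have total weight at most $1$. So the limit is at most $\mathcal N$. The lemma follows because $J+2\leq\Delta$.
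\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:acyclic}]
We first show that
\begin{equation}\label{eq:maxdeg}
 \dalpha(D)\geq\frac{n\log\Delta}{10g\Delta}.
\end{equation}
The greedy algorithm gives $\dalpha(D)\geq n/(\Delta+1)$, so we may assume that $g\leq\log\Delta$. Apply \eqref{eq:jensen} to $Z_*$, with a random set that contains each vertex independently with probability $\rho=\log\Delta/(g\Delta)$. This gives
\[
 \log Z_*\geq n\rho\log(1/\rho)-n\rho-\tfrac12 gn\Delta\rho^2
 = n\rho\big(\log(1/\rho)-1-\tfrac12\log\Delta\big)\geq\tfrac14 n\rho\log\Delta.
\]
As $\rho\geq1/\Delta$, Lemma~\ref{lemma:count} yields $\log\mathcal N\geq\frac15n\rho\log\Delta$. On the other hand, writing $\alpha=\dalpha(D)$,
\[
 \mathcal N\leq\sum_{i\leq\alpha}\binom ni\leq\left(\frac{en}{\alpha}\right)^{\alpha}\leq\big(e(\Delta+1)\big)^{\alpha}\leq\Delta^{2\alpha}.
\]
Comparing the two bounds proves \eqref{eq:maxdeg}.

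Now suppose only that the average degree is at most $d$. At least half of the vertices have degree at most $2d$. If $d$ is large, apply \eqref{eq:maxdeg} to the subdigraph they induce, with $\Delta=\lfloor 2d\rfloor$ and $g=O(r\log\log d)$. If $d$ is bounded, the greedy bound for this subdigraph suffices.
\end{proof}

\section{Proof of Theorem \ref{theo:color}}\label{sec:color}

We now use a system in which each vertex may split its label individually, at a price. Put $\ell=\lceil\sqrt{\log\Delta}\rceil$ and $\eta=e^{-21\ell}$. Let $\Sigma$ be the set of binary strings of length at most $\ell$, including the empty string. Write $a\prec b$ if neither string is a prefix of the other and $a$ precedes $b$ lexicographically. This is a strict partial order, and $a\prec b$ remains true when either string is extended.

Two adjacent labeled vertices form a \emph{forward} pair if they form a simple pair whose arc $u\to v$ satisfies $\sigma(u)\prec\sigma(v)$. Otherwise they form a \emph{conflict}. Define
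\[
 \lambda(a)=\Delta^{-9/10}\eta^{|a|},\qquad \beta=\log\big(4K|\Sigma|t\eta^{-2}\big),\qquad h=\frac{\log\Delta}{20(1+\beta)}.
\]
Forward pairs have the factor $e^{-1}$, and conflicts have the factor $e^{-1-\beta}$. Observe that
\begin{equation}\label{eq:beta}
 \beta=O\big(\sqrt{\log\Delta}+r\log\log\Delta\big),\qquad \sum_a\lambda(a)\leq2\Delta^{-9/10}.
\end{equation}
Our goal is to prove that $\dchi(D)=O(\Delta/h)$.

Say that $x\in S$ is \emph{blamed} if it forms a conflict with a vertex $u$ such that
\[
 c_{\sigma-x-u}(u,\sigma(u))\leq c_{\sigma-x-u}(x,\sigma(x)).
\]
Let $I=I(\sigma)$ be the set of vertices of $S$ that are not blamed. Every conflict has a blamed end, so $I$ is acyclic. Whether $x\in I$ depends only on the restriction of $\sigma$ to the vertices within distance $3$ of $x$. Call a vertex $x$ \emph{light} if $|N(x)\cap S|\leq h$, and put $\nu=\Delta^{-19/20}$.

\begin{lemma}\label{lemma:local}
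Conditionally on the restriction of $\sigma$ to any set disjoint from $N[x]$,
\[
 \P[x\in I]\geq\tfrac14\,\P[x\in S]+\tfrac18\,\nu\,\P[x\text{ is light}]-\Delta^{-15}.
\]
\end{lemma}

\begin{proof}
We begin by bounding $T(x)$. Labels of length $\ell$ have activity at most $\Delta^{-21}$, so they contribute at most $\Delta^{-19}$. Let $|a|<\ell$ and $u\in N_1(x)$. Name the strings $a0$ and $a1$ as $a'$ and $a''$, in such a way that labeling $x$ by $a'$ and $u$ by $a''$ makes the pair forward. Extending a label never turns a forward pair into a conflict. Hence $y(x,a')\geq\eta\,y(x,a)$ and $y(u,a'')\geq\eta\,y(u,a)$. By \eqref{eq:two},
\[
 \E\big[y(x,a)y(u,a)\big]\leq e\,\eta^{-2}\,\P[\sigma(x)=a',\ \sigma(u)=a''].
\]
For fixed $u$, the events on the right are disjoint for different $a$. Summing and using \eqref{eq:degree}, we get
\[
 T(x)\leq e\,\eta^{-2}\big(t\,p(x)+2\Delta^{-18}\big).
\]
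Now \eqref{eq:two} and \eqref{eq:key} give
\[
 \P[x\text{ is blamed}]\leq e^{-1-\beta}M(x)\leq\frac{p(x)+T(x)}{4e\,t\,\eta^{-2}}+\Delta^{-16}\leq\frac{p(x)}2+\Delta^{-15}.
\]
Thus $\P[x\in I]\geq p(x)/2-\Delta^{-15}$.

If $x$ is light and $x\notin S$, then the empty string $a$ satisfies $y(x,a)\geq\Delta^{-9/10}e^{-(1+\beta)h}=\nu$. It follows that $p(x)\geq\nu\,(\P[x\text{ is light}]-p(x))$, and so $p(x)\geq\frac12\nu\,\P[x\text{ is light}]$. Together, the two estimates prove the lemma.
\end{proof}

For a vertex $z$, define
\[
 X_z(\sigma)=\tfrac14|N(z)\cap S|+\tfrac18\,\nu\,|\{x\in N(z):x\text{ is light}\}|-|N(z)\cap I|.
\]
We color $D$ in rounds, using $b=\lceil\Delta^{1/2}\rceil$ new colors in each round.

\begin{lemma}\label{lemma:round}
There are labelings $\sigma_1,\ldots,\sigma_b$ such that every vertex $z$ satisfies $\sum_{i=1}^bX_z(\sigma_i)\leq b$ and belongs to fewer than $50$ of the sets $S(\sigma_i)$.
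\end{lemma}

\begin{proof}
Take $b$ independent outputs of the Random Labeling Procedure. Let $A_z$ be the event that one of the two requirements fails at $z$. This event is determined by the restrictions of the labelings to the vertices within distance $4$ of $z$.

Fix $z$ and condition on the restrictions of all $\sigma_i$ to the vertices at distance greater than $2$ from $z$. The labelings remain independent, and Lemma~\ref{lemma:local} gives $\E X_z(\sigma_i)\leq\Delta^{-14}$. By erasing labels and using \eqref{eq:beta}, we see that any $U\subseteq N[z]$ is contained in $S(\sigma_i)$ with probability at most $(2\Delta^{-9/10})^{|U|}$. A union bound shows that $z$ lies in at least $50$ of the sets with probability at most
\[
 \binom b{50}(2\Delta^{-9/10})^{50}\leq\Delta^{-20}.
\]
Similarly, with $R=\Delta^{1/5}$, we have $\P[|N(z)\cap S(\sigma_i)|>R]\leq e^{-R}$.

Let $X'_i=X_z(\sigma_i)\,\ind[|N(z)\cap S(\sigma_i)|\leq R]$. Then $|X'_i|\leq R$. Since $|X_z|\leq\Delta$, we also have $\E X'_i\leq\Delta^{-14}+\Delta e^{-R}\leq1/2$. By Theorem~\ref{theo:hoeffding},
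\[
 \P\Big[\sum_iX_z(\sigma_i)>b\Big]\leq be^{-R}+\exp\big(-b/(8R^2)\big)\leq\Delta^{-20}.
\]
So $A_z$ has conditional probability at most $2\Delta^{-20}$.

The conditioning determines $A_{z'}$ whenever $z'$ is at distance greater than $6$ from $z$. We may therefore apply Theorem~\ref{theo:LLL}, with $\Gamma(z)$ the ball of radius $6$ around $z$, $k=2\Delta^6$, and $p=2\Delta^{-20}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:color}]
If $\Delta$ is bounded or $h<1000$, then the theorem follows from $\dchi(D)\leq\Delta+1$ and \eqref{eq:beta}. So assume that $\Delta$ is large and $h\geq1000$.

We perform $\lceil400\Delta/(hb)\rceil$ rounds, keeping all parameters fixed. In each round, apply Lemma~\ref{lemma:round} to the subdigraph induced by the uncolored vertices. Introduce a new color for each $\sigma_i$, and give every vertex of $\bigcup_iI(\sigma_i)$ the color of one set $I(\sigma_i)$ that contains it. All color classes are acyclic. The total number $q$ of labelings, and of colors, satisfies
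\[
 400\Delta/h\leq q\leq400\Delta/h+b\leq\Delta.
\]

Let $z$ be a vertex that remains uncolored at the end. Each neighbor of $z$ belongs to at most $49$ of the $q$ sets $I(\sigma)$, since it is colored in at most one round. Summing the inequalities of Lemma~\ref{lemma:round} over all rounds, we obtain
\begin{equation}\label{eq:total}
 \sum_\sigma\Big(\tfrac14|N(z)\cap S(\sigma)|+\tfrac18\,\nu\,|\{x\in N(z):x\text{ is light in }\sigma\}|\Big)\leq q+49\Delta\leq50\Delta.
\end{equation}
Here each term refers to the subdigraph in which $\sigma$ was chosen. The first part of the sum shows that $z$ fails to be light in at most $200\Delta/h\leq q/2$ of the labelings.

This holds for every vertex that remains uncolored. So if $z$ has $d'$ uncolored neighbors at the end, the second part of the sum in \eqref{eq:total} gives $\frac18\nu\,d'\,q/2\leq50\Delta$. Consequently,
\[
 d'\leq 2h/\nu=2h\Delta^{19/20}.
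\]
The remaining vertices can thus be colored greedily with at most $2h\Delta^{19/20}+1$ new colors. Since $h\leq\log\Delta$, we have used $O(\Delta/h)$ colors in total, and \eqref{eq:beta} completes the proof.
\end{proof}

\section{Proof of Corollary \ref{corl}}\label{sec:corl}

We may assume that $\Delta$, $m$, and $k$ are large.

\begin{proof}[Proof of {\normalfont(i)}]
By Theorem~\ref{theo:acyclic}, there is $H=\Theta(\log\Delta/\log\log\Delta)$ such that every vertex set $U$ contains an acyclic set of size at least $H|U|/\Delta$. Put $L=\lceil\Delta/H\rceil$ and $s=\lceil\log_2(4H)\rceil$. By linear programming duality, it suffices to find, for every positive weight function $w$ on $V=V(D)$, an acyclic set of weight at least $w(V)/(8Ls)$.

Let $V_j=\{v:2^j\leq w(v)<2^{j+1}\}$. Keep only the indices $j$ in one residue class modulo $s$, chosen so that the corresponding sets $V_j$ have total weight at least $w(V)/s$. Removing largest acyclic sets one after another, we find $L$ disjoint, possibly empty, acyclic subsets of $V_j$ that cover at least half of its vertices. They cover at least a quarter of its weight. Pick one of them uniformly at random, independently for each $j$, and let $A$ be the union of the chosen sets. Then $\E\,w(A)\geq w(V)/(4Ls)$.

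Delete from $A$ every vertex that has a neighbor in $A$ from a class of larger index. The remaining set is acyclic. Each vertex lies in $A$ with probability at most $1/L$, so the expected deleted weight is at most
\[
 2^{1-s}\,\frac{\Delta}{L}\,\E\,w(A)\leq\tfrac12\,\E\,w(A).
\]
Some outcome therefore has the required weight.
\end{proof}

\begin{proof}[Proof of {\normalfont(ii)}]
Color the vertices of degree at most $m^{1/3}$ greedily with $m^{1/3}+1$ colors. At most $2m^{2/3}$ vertices remain. Put $n_0=\sqrt{m\log\log m}$.

When $n\geq n_0$ vertices remain, Theorem~\ref{theo:acyclic} with $d=2m/n\geq m^{1/3}$ gives an acyclic set of size at least $\delta n^2$, where $\delta=\Theta(\log m/(m\log\log m))$. Removing this set either exhausts the digraph or increases $1/n$ by at least $\delta$. So after at most $1+1/(\delta n_0)=O(n_0/\log m)$ removals, fewer than $n_0$ vertices remain.

Every oriented graph on $n$ vertices has an acyclic set of size at least $\log_2n$ \cite{Ste,EM}. Removing such sets until at most $\sqrt{n_0}$ vertices are left, we color the rest with $O(n_0/\log n_0)$ colors.
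\end{proof}

\begin{proof}[Proof of {\normalfont(iii)}]
Let $q=\lceil k/(\log k)^{1/4}\rceil$. The vertices with $\min\{d^+(v),d^-(v)\}<q$ can be colored greedily with $q$ colors: give each vertex a color that is absent from its out-neighbors or absent from its in-neighbors. Every other vertex has degree at most $2k^2/q\leq2k(\log k)^{1/4}$. By Theorem~\ref{theo:color}, these vertices can be colored with $O(k/(\log k)^{1/4})$ further colors.
\end{proof}

\end{document}
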